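\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eorb}{e_{\mathrm{orb}}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The Bogomolov--Miyaoka--Yau inequality and smoothable singularities]{The Bogomolov--Miyaoka--Yau inequality for surfaces with smoothable singularities}
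\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J17, 14E30, 32S30, 57K43}
\keywords{Bogomolov--Miyaoka--Yau inequality, Milnor fiber, normal crossing surface, rational blowdown, rational homology projective plane}

\begin{abstract}
Let \(Y\) be a normal complex projective surface with a smoothing chosen at each singular point. Replacing the singular points by their Milnor fibers gives a closed symplectic four-manifold \(Z\), even when \(Y\) has no global smoothing. We prove that \(c_2(Z)\geq0\) and \(c_1^2(Z)\leq3c_2(Z)\), unless \(Z\) is ruled over a curve of genus at least two. Nothing is assumed about the type of the singularities, the canonical divisor, or the fundamental group. If \(c_1^2(Z)=3c_2(Z)>0\), then \(Z\) is the projective plane or has a degree-one map to a ball quotient. In particular, no rational blowdown of complex curves on a projective surface yields an exotic projective plane. The proof is a minimal model program for normal crossing surfaces satisfying the triple point formula, which runs without an ambient threefold. As an application, we classify the rational homology projective planes whose singularities admit rational homology disk smoothings.
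\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Bogomolov--Miyaoka--Yau inequality for singular surfaces that can be smoothed locally, but perhaps not globally. We prove the inequality for normal projective surfaces with arbitrary smoothable singularities and describe the case of equality. We deduce it from a second theorem, on surfaces with normal crossings. The equality statement then leads to a classification of rational homology projective planes with rational homology disk singularities.

Let \(Y\) be a normal complex projective surface. Suppose that a smoothing is given for each singular point \(p\), with Milnor fiber \(M_p\) and Milnor number \(\mu_p=b_2(M_p)\). Remove a conical neighborhood of each \(p\) and insert \(M_p\), using the natural identification of the boundaries. We call this operation \emph{Milnor fiber surgery}. The resulting closed four-manifold \(Z\) is symplectic; see Park--Stipsicz~\cite{ParkStipsicz} and Section~\ref{sec:construction}. Writing \(e\) for the topological Euler characteristic, we have
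\begin{equation}\label{eq:chern}
 c_2(Z)=e(Y)+\sum_p\mu_p,\qquad c_1^2(Z)+c_2(Z)=12\chi(\OO_Y).
\end{equation}
When every \(\mu_p\) is zero, \(Z\) is a rational blowdown of a resolution of \(Y\), in the sense of Fintushel--Stern~\cite{FS} and Stipsicz--Szab\'o--Wahl~\cite{SSW}.

\subsection{The inequality}

Miyaoka~\cite{Miyaoka77} and Yau~\cite{Yau} proved that a surface of general type satisfies \(c_1^2\leq3c_2\). The same inequality is conjectured for all closed symplectic four-manifolds other than irrational ruled ones; see Kirby~\cite[Problem~4.90]{Kirby}, and Koll\'ar~\cite{KollarBMY} for related questions on singular surfaces. Gompf~\cite{Gompf} asked whether these manifolds satisfy \(c_2\geq0\).

If the local smoothings come from a projective smoothing of \(Y\), then \(Z\) is a projective surface and the classical theory applies. In general there is an obstruction, and \(Z\) can violate the inequalities of complex geography. For example, the rational blowdown of a section of the elliptic surface \(E(4)\) violates Noether's inequality; see Gompf~\cite{Gompf} and Fintushel--Stern~\cite{FS}. Milnor fiber surgery is thus a natural source of potential counterexamples. We show that it produces none.

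\begin{maintheorem}[Theorem~\ref{thm:surgery}]\label{main:A}
Let \(Z\) be obtained from a normal projective surface \(Y\) by Milnor fiber surgery. Unless \(Z\) is diffeomorphic to a blowup of a ruled surface over a curve of genus at least two,
\[
 c_2(Z)\geq0,\qquad c_1^2(Z)\leq3c_2(Z).
\]
If \(c_1^2(Z)=3c_2(Z)>0\), then either \(Z\) is diffeomorphic to \(\PP^2\), or there is a degree-one map from \(Z\) to a smooth compact ball quotient which is an isomorphism on rational cohomology. In the second case, if the singularities of \(Y\) are rational, then \(Y\) is that ball quotient.
\end{maintheorem}

The closest earlier results are the logarithmic and orbifold inequalities of Miyaoka~\cite{Miyaoka84}, Kobayashi--Nakamura--Sakai~\cite{KNS}, Megyesi~\cite{Megyesi}, and Langer~\cite{Langer}. Wahl~\cite{WahlMY} treats general normal surfaces and local analogues of the inequality. The global inequalities in these papers require nonnegative logarithmic Kodaira dimension. Beyond log canonical singularities, this can fail even when \(K_Y\) is ample. An example is the projective cone over a curve of genus \(g\) with a line bundle of degree \(0<d<2g-2\), whose smooth locus is ruled by affine lines. Theorem~\ref{main:A} needs no such hypothesis, and the smoothings need not be \(\Q\)-Gorenstein.

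\begin{remark*}
We do not prove the conjecture for all symplectic four-manifolds. Our argument uses the complex structure of each piece. It does not apply to configurations of symplectic curves that are not holomorphic, or to fillings that are not Milnor fibers.
\end{remark*}

\subsection{Normal crossing surfaces}

Let \(X=\bigcup S_i\) be a connected projective surface with simple normal crossings, and let \(D_i\subset S_i\) be the double locus. We say that \(X\) satisfies the \emph{triple point formula} if the two self-intersection numbers of every double curve add up to minus the number of triple points on it. This holds for the central fiber of a semistable degeneration. It does not imply smoothability, even in the stronger form of Friedman's \(d\)-semistability~\cite{Friedman}; see Persson--Pinkham~\cite{PP}. Put
\[
 c_1^2(X)=\sum_i(K_{S_i}+D_i)^2,\qquad c_2(X)=\sum_ie(S_i\setminus D_i).
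\]

\begin{maintheorem}[Theorem~\ref{thm:configuration}]\label{main:B}
Suppose that \(X\) satisfies the triple point formula. Then at least one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(c_2(X)\geq0\) and \(c_1^2(X)\leq3c_2(X)\);
\item \(\chi(\OO_X)<0\), \(c_1^2(X)\leq8\chi(\OO_X)\), and every \(S_i\) is birationally ruled.
\end{enumerate}
\end{maintheorem}

The proof allows the double curves to be glued by diffeomorphisms instead of isomorphisms. It therefore also covers twisted symplectic sums of projective surfaces along complex curves; see Remark~\ref{rem:sums}.

\subsection{Rational homology projective planes}

Since the work of J.~Park~\cite{JPark}, rational blowdowns have been a main source of small exotic four-manifolds. For configurations of complex curves that resolve cyclic quotient singularities, the orbifold inequality shows that the method cannot reach an exotic \(\PP^2\). Most of the other singularities with rational homology disk (QHD) smoothings, found by Stipsicz--Szab\'o--Wahl~\cite{SSW}, are not log canonical. Theorem~\ref{main:A} excludes them too, because a degree-one map is surjective on fundamental groups. It also gives a complete classification.

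\begin{maintheorem}[Theorem~\ref{thm:planes}]\label{main:C}
The normal projective surfaces with the rational homology of \(\PP^2\), all of whose singular points admit QHD smoothings, are the following:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the smooth fake projective planes;
\item the partial \(\Q\)-Gorenstein smoothings of \(\PP(a^2,b^2,c^2)\), where \(a^2+b^2+c^2=3abc\);
\item the six surfaces of Canedo--Urz\'ua~\cite[Theorem~1.1]{CUplane}.
\end{enumerate}
\end{maintheorem}

The surfaces in (ii) and (iii) are the degenerations of \(\PP^2\) with rational singularities, by Manetti~\cite{Manetti}, Hacking--Prokhorov~\cite{HP}, and Canedo--Urz\'ua~\cite{CUplane}. The last paper assumes Wahl's conjecture that QHD singularities are weighted homogeneous, now proved by Park--Shin~\cite{ParkShin}; see also Beke--Park--Shin--Stipsicz~\cite{BPSS}. What is new in Theorem~\ref{main:C} is that neither a global smoothing nor the sign of \(K_Y\) is assumed.

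\subsection{Methods of proof}

Semistable reduction of the local smoothings replaces \(Y\) by a normal crossing surface \(X\) with the Chern numbers of \(Z\). If every \(K_{S_i}+D_i\) is nef, the logarithmic inequalities for the components add up to the desired one. For an actual degeneration one reaches this situation by the semistable minimal model program of Tsunoda~\cite{Tsunoda} and Kawamata~\cite{Kawamata}. Here there is no threefold on which to run it.

We run the program on the surface itself. The steps are modeled on the effect of threefold contractions and flips on a central fiber with orbifold normal crossings; compare Hacking~\cite{Hacking} and Canedo--Urz\'ua~\cite{CUelliptic}. As in de Fernex--Koll\'ar--Xu~\cite{dFKX}, they collapse the dual complex. The main point is to allow arbitrary quotient singularities away from the double curves, smoothable or not. A flip is then a contraction on one component together with a toric blowup on a neighboring one, and it always exists. At each step \(c_1^2\) does not decrease and \(c_2\) does not increase.

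\subsection*{Organization}

Section~\ref{sec:pairs} collects facts on surface pairs, and Section~\ref{sec:configurations} defines the glued surfaces on which the program runs. Section~\ref{sec:mmp} constructs the program. Sections~\ref{sec:inequality}, \ref{sec:surgery}, and~\ref{sec:planes} prove Theorems~\ref{main:B}, \ref{main:A}, and~\ref{main:C}, respectively. All varieties are defined over \(\C\).

\section{Surface pairs}\label{sec:pairs}

A \emph{pair} \((S,D)\) consists of a connected normal projective surface and a reduced divisor, possibly zero, such that \((S,D)\) is divisorial log terminal. We recall its local structure from Koll\'ar--Mori~\cite[\S4.1]{KM} and Koll\'ar~\cite[\S3.3]{KollarBook}. The surface \(S\) has quotient singularities and is therefore \(\Q\)-factorial. The components of \(D\), called \emph{boundary curves}, are smooth. They meet only at smooth points of \(S\), transversally and two at a time. These points are the \emph{nodes}. At any other point \(p\in D\), the pair is the quotient of \((\C^2,\{y=0\})\) by a diagonal cyclic group of some order \(m_p\geq1\) acting freely outside the origin.

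If a boundary curve \(C\) has genus \(g(C)\) and contains \(t(C)\) nodes, adjunction gives
\begin{equation}\label{eq:adjunction}
 (K_S+D)\cdot C=2g(C)-2+t(C)+\sum_{p\in C}\Bigl(1-\frac1{m_p}\Bigr),
\end{equation}
where \(m_p=1\) at a node.

We use the cone and contraction theorems as in \cite[\S3]{KM}. Let \(\varphi\colon S\to W\) contract a \((K_S+D)\)-negative extremal face. Then \(R^1\varphi_*\OO_S=0\), so every fiber has vanishing first rational cohomology. In particular, a one-dimensional fiber with \(l\) components consists of rational curves and has Euler characteristic \(l+1\). If \(\varphi\) is birational, then \((W,\varphi_*D)\) is again a pair.

\subsection{Slopes and birational morphisms}

Let \(p\) be a point of a boundary curve \(C\). Take a resolution \(\rho\) of \(S\), and let \(\widetilde C\) be the strict transform of \(C\). Let \(G_p\) be the part of \(\rho^*C-\widetilde C\) lying over \(p\). The \emph{slope} of \(C\) at \(p\) is
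\[
 \sigma_p:=G_p\cdot\widetilde C\in\Q/\Z.
\]
A further point blowup changes \(G_p\cdot\widetilde C\) by an integer, so the slope is well defined. On the minimal resolution, \(\widetilde C\) meets an end of the exceptional chain, and \(G_p\cdot\widetilde C=q/m_p\) with \(q\) prime to \(m_p\). Hence
\begin{equation}\label{eq:slope}
 \sigma_p\text{ has order }m_p\text{ in }\Q/\Z,\qquad C^2\equiv\sum_{p\in C}\sigma_p\pmod\Z.
\end{equation}

\begin{lemma}\label{lem:birational}
Let \(\varphi\colon(S,D)\to(S',D')\) be a birational morphism of pairs with \(D'=\varphi_*D\). Let \(\Phi\) be a one-dimensional fiber, lying over \(p'\), and let \(E\) be the part of \(K_S+D-\varphi^*(K_{S'}+D')\) supported on \(\Phi\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item The point \(p'\) contributes \(-E^2\geq0\) to \((K_{S'}+D')^2-(K_S+D)^2\). If \(\Phi\) is an irreducible curve \(\Gamma\), then \(-E^2=((K_S+D)\cdot\Gamma)^2/(-\Gamma^2)\).
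\item Let \(C\) be a boundary curve whose image is a curve \(C'\) through \(p'\), and let \(p\in C\) lie over \(p'\). Let \(G\) be the part of \(\varphi^*C'-C\) supported on \(\Phi\), and put \(\varepsilon=G\cdot C\). Then \(\varepsilon>0\), the point \(p'\) contributes \(\varepsilon\) to \(C'^2-C^2\), and
\[
 \sigma_{p'}=\sigma_p+\varepsilon.
\]
If \(\Phi=\Gamma\) is irreducible, then \(\varepsilon=(C\cdot\Gamma)^2/(-\Gamma^2)\).
\item Suppose in addition that neither \(p\) nor \(p'\) is a node, and put \(\delta=1/m_{p'}-1/m_p\). Then
\[
 E\cdot C=\delta,\qquad -E^2\geq\delta^2/\varepsilon,
\]
with equality if \(\Phi\) is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
Pullbacks are orthogonal to the curves in \(\Phi\), and the intersection form on these curves is negative definite. This gives (i), the identities \(\varepsilon=-G^2\) and \(E\cdot C=-E\cdot G\), and the numerical assertions in (ii). The formula for the slope follows by computing both slopes on one resolution of \(S\).

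In (iii), the different of \((S,D)\) on \(C\) has coefficient \(1-1/m_p\) at \(p\), and that of \((S',D')\) has coefficient \(1-1/m_{p'}\) at \(p'\). The different is compatible with pullback; see Koll\'ar~\cite[\S4.1]{KollarBook}. The difference of these coefficients is therefore \(E\cdot C\). The inequality is the Cauchy--Schwarz inequality for \(E\) and \(G\).
\end{proof}

The next lemma supplies the flipped curves.

\begin{lemma}\label{lem:toric}
Let \((T,B)\) be a pair, let \(p\) be a point of a boundary curve \(C\) other than a node, and let \(\varepsilon>0\) be rational. There is a projective birational morphism \(T^+\to T\) with a single exceptional curve \(\Gamma^+\simeq\PP^1\), lying over \(p\), with the following properties. The strict transform \(B^+\) makes \((T^+,B^+)\) a pair and meets \(\Gamma^+\) in one point \(p^+\), and
\[
 (C^+)^2=C^2-\varepsilon,\qquad \sigma_{p^+}=\sigma_p-\varepsilon.
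\]
\end{lemma}

\begin{proof}
The germ at \(p\) is the toric germ of a cone spanned by \((0,1)\) and \((1,\lambda)\) for the lattice \(\Z^2\). Here \(\lambda\in\Q\), and \((0,1)\) corresponds to \(C\). Subdivide the cone along the ray through \((1,\lambda+\varepsilon)\), with primitive generator \(m(1,\lambda+\varepsilon)\). This is the normalized blowup of an ideal of finite colength, so it defines a projective surface \(T^+\). The new pair is purely log terminal along \(\Gamma^+\). The pullback of \(C\) is \(C^++m\varepsilon\Gamma^+\), and \(C^+\cdot\Gamma^+=1/m\). Now apply Lemma~\ref{lem:birational}(ii).
\end{proof}

\subsection{The logarithmic inequality}

For a surface \(U\) with quotient singularities and local groups \(G_x\), put
\[
 \eorb(U)=e(U)-\sum_x\Bigl(1-\frac1{|G_x|}\Bigr).
\]
We use the following two known results. The first is a special case of Langer~\cite[Theorem~0.1]{Langer}; see also Megyesi~\cite{Megyesi}. The second is due to Kobayashi--Nakamura--Sakai~\cite{KNS}; see also Kobayashi~\cite{Kobayashi}.

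\begin{theorem}\label{thm:logBMY}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let \((S,D)\) be a pair with \(\nu\) nodes, and let \(n\) be a positive integer or \(\infty\). If a positive multiple of \(K_S+(1-1/n)D\) is effective, then
\[
 \Bigl(K_S+\bigl(1-\tfrac1n\bigr)D\Bigr)^2\leq
 3\Bigl(\eorb(S\setminus D)-\frac{(K_S+D)\cdot D}{n}+\frac{\nu}{n^2}\Bigr).
\]
\item Let \(\overline S\) be a projective log canonical surface with \(K_{\overline S}\) ample, and let \(U\) be its log terminal locus. Then \(K_{\overline S}^2\leq3\eorb(U)\). If equality holds, then \(U\) is a finite-volume quotient of the complex two-ball by a discrete group.
\end{enumerate}
\end{theorem}

The bracket in (i) is the Euler number of the orbifold with multiplicity \(n\) along \(D\), rewritten by \eqref{eq:adjunction}. Its local groups have order \(n^2\) at the nodes and \(nm_p\) at the other points of \(D\). If \(K_S+D\) is nef, then it is semiample by abundance for surfaces, and the case \(n=\infty\) gives
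\begin{equation}\label{eq:nefBMY}
 0\leq(K_S+D)^2\leq3\eorb(S\setminus D)\leq3e(S\setminus D).
\end{equation}

\begin{lemma}\label{lem:equalitypair}
Let \((S,D)\) be a pair with \(K_S+D\) nef and \((K_S+D)^2=3e(S\setminus D)>0\). Then \(S\setminus D\) is a smooth ball quotient, and every boundary curve \(C\) satisfies
\[
 (K_S+D)\cdot C=0,\qquad C^2<0,\qquad t(C)=0.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:nefBMY}, \(S\setminus D\) is smooth. For large \(n\), the divisor \(K_S+(1-1/n)D\) is big. The terms of order \(1/n\) in Theorem~\ref{thm:logBMY}(i) then give \((K_S+D)\cdot D\leq0\). Thus \((K_S+D)\cdot C=0\) for all \(C\), and \(D\) is negative definite by the Hodge index theorem.

Let \(S\to\overline S\) be the log canonical model. It contracts \(D\) onto the complement of the log terminal locus \(U\). We can first contract, one at a time, the exceptional curves not contained in \(D\). Each has nonpositive canonical degree, so it is a smooth rational curve and the surface stays log terminal. Each meets the boundary in at most one point, by the connectedness theorem \cite[Theorem~5.48]{KM}. Hence each contraction lowers the Euler characteristic of the complement of the boundary by one. Since \(K_{\overline S}^2=3e(S\setminus D)\), Theorem~\ref{thm:logBMY}(ii) shows that there is no such curve and that \(U=S\setminus D\) is a finite-volume ball quotient. In particular, its ends have virtually nilpotent fundamental groups.

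Suppose that a connected component of \(D\) contains a node. By \eqref{eq:adjunction}, it is a cycle of rational curves, or a chain of rational curves whose two end curves each carry two points of order two. It therefore contracts to a cusp singularity or to a quotient of a cusp by an involution. Its link is then finitely covered by a torus bundle over the circle with hyperbolic monodromy. The fundamental group of such a link is not virtually nilpotent, a contradiction.
\end{proof}

\section{Semistable configurations}\label{sec:configurations}

We now define a class of glued surfaces that is closed under the steps of the program.

\begin{definition}\label{def:configuration}
A \emph{semistable configuration} \(X\) consists of finitely many pairs \((S_i,D_i)\), called its \emph{components}, and a gluing of their boundary curves. Each boundary curve \(C\) is identified with exactly one boundary curve \(C^\dagger\) of a different component by an orientation-preserving diffeomorphism. We require the following.
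\begin{enumerate}[label=\textup{(C\arabic*)}]
\item Nodes are glued to nodes. Each equivalence class of nodes, called a \emph{triple point}, consists of three points on three different components.
\item Corresponding points of \(C\) and \(C^\dagger\) have opposite slopes.
\item \(C^2+(C^\dagger)^2+t(C)=0\) for every boundary curve \(C\).
\item The glued space, also denoted by \(X\), is connected. There are ample \(\R\)-divisors \(H_i\) on \(S_i\) having equal degrees on each two glued curves.
\end{enumerate}
The image of \(C\) and \(C^\dagger\) in \(X\) is a \emph{double curve}. We call \(X\) \emph{regular} if every \(S_i\) is smooth.
\end{definition}

A projective simple normal crossing surface satisfying the triple point formula is a regular semistable configuration. Let \(D_{ij}\) be the sum of the boundary curves of \(S_i\) glued to \(S_j\). By (C1), the two branches at a node are glued to different components. Thus \(D_{ij}\) is a disjoint union of curves.

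Let \(N^1(X)\subseteq\bigoplus_iN^1(S_i)_\R\) be the space of tuples having equal degrees on each two glued curves, and put \(\alpha\cdot\beta=\sum_i\alpha_i\cdot\beta_i\). A class is \emph{nef} or \emph{ample} if all its entries are. By (C1), (C2), \eqref{eq:adjunction}, and \eqref{eq:slope}, the tuple
\[
 K:=(K_{S_i}+D_i)_i
\]
belongs to \(N^1(X)\).

The following classes replace the components of a central fiber, viewed as divisors on a threefold. Define \(\xi_i\) by
\[
 \xi_i|_{S_i}=-D_i,\qquad \xi_i|_{S_j}=D_{ji}\quad(j\ne i).
\]
If \(C\subset S_i\) is glued to \(C^\dagger\subset S_j\), then (C3) gives \(-D_i\cdot C=(C^\dagger)^2=D_{ji}\cdot C^\dagger\). On a double curve not lying on \(S_i\), both degrees of \(\xi_i\) count the triple points involving \(S_i\). Hence \(\xi_i\in N^1(X)\), and
\begin{equation}\label{eq:xi}
 \xi_j\cdot C=C^2,\qquad \xi_i\cdot C=(C^\dagger)^2\qquad(C\subseteq D_{ij}).
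\end{equation}
The definitions also give \(\sum_i\xi_i=0\) and \(\xi_i\cdot\alpha=0\) for all \(\alpha\in N^1(X)\).

The \emph{dual complex} \(\mathcal D(X)\) has a vertex for each component, an edge for each double curve, and a triangle for each triple point. Let \(\tau\) be the number of triple points, and define
\[
\begin{aligned}
 c_1^2(X)&=K^2,& c_2(X)&=\sum_ie(S_i\setminus D_i),\\
 \chi(X)&=\sum_i\chi(\OO_{S_i})-\sum_{\text{double curves}}(1-g(C))+\tau,&
 b(X)&=b_1(X)+b_1(\mathcal D(X)).
\end{aligned}
\]
For a normal crossing surface, \(\chi(X)=\chi(\OO_X)\).

\begin{lemma}\label{lem:noether}
If \(X\) is regular, then \(c_1^2(X)+c_2(X)=12\chi(X)\).
\end{lemma}

\begin{proof}
If \(D_i\) has \(\nu_i\) nodes, then Noether's formula and adjunction give
\[
 (K_{S_i}+D_i)^2+e(S_i\setminus D_i)
 =12\chi(\OO_{S_i})-\sum_{C\subseteq D_i}\bigl(6(1-g(C))+C^2\bigr)+3\nu_i.
\]
Sum over \(i\). Every double curve occurs twice, \(\sum\nu_i=3\tau\), and (C3) gives \(\sum C^2=-3\tau\).
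\end{proof}

\section{The minimal model program for configurations}\label{sec:mmp}

Write \([X]=\sum_i[S_i]\in H_4(X;\Z)\). We call a continuous map from \(X\) to a manifold \emph{admissible} if it is constant on every rational curve of every component.

\begin{theorem}\label{thm:mmp}
For every semistable configuration \(X\), there is a semistable configuration \(X'\) with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(c_1^2(X')\geq c_1^2(X)\), \(c_2(X')\leq c_2(X)\), \(\chi(X')=\chi(X)\), and \(b(X')=b(X)\).
\item The components of \(X'\) are birational to distinct components of \(X\). The remaining components of \(X\) are birationally ruled.
\item Every admissible map \(f'\) on \(X'\) determines an admissible map \(f\) on \(X\) with \(f_*[X]=f'_*[X']\). The two maps agree on a dense open subset of each surviving component.
\end{enumerate}
Moreover, \(X'\) is of one of the following types.
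\begin{enumerate}
\item[\textup{(N)}] Its class \(K'\) is nef.
\item[\textup{(F)}] It is a single log terminal del Pezzo surface. In particular, \(\chi(X')=1\) and \(c_2(X')\geq3\).
\item[\textup{(R)}] Its components are birationally ruled, \(c_2(X')\geq4\chi(X')\), and \(b(X')=2-2\chi(X')\).
\end{enumerate}
If \(K^2>0\) and \(K\cdot H\geq0\) for some ample \(H\in N^1(X)\), then \(X'\) can be chosen of type \textup{(N)}.
\end{theorem}

The proof is completed in Section~\ref{sec:proofmmp}. We first choose an extremal contraction and then construct one step.

\subsection{Extremal curves}

\begin{lemma}\label{lem:ray}
Suppose that \(K\) is not nef. For \(H\) in a dense subset of the ample cone of \(N^1(X)\), there are \(s>0\), contractions \(\varphi_i\colon S_i\to W_i\), and a linear form \(\ell\) on \(N^1(X)\) with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each \(\varphi_i\) contracts a \((K_{S_i}+D_i)\)-negative extremal face, and at least one of these faces is nonzero.
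\item The restriction of \(A:=H+sK\) to \(S_i\) is the pullback of an ample class on \(W_i\).
\item Every curve \(\Gamma\) contracted by some \(\varphi_i\) satisfies \(\alpha\cdot\Gamma=(-K\cdot\Gamma)\,\ell(\alpha)\) for all \(\alpha\in N^1(X)\).
\end{enumerate}
\end{lemma}

\begin{proof}
By the cone theorem, the components have countably many \(K\)-negative extremal rays, spanned by curves \(\Gamma_n\). Put
\[
 \ell_n(\alpha)=\frac{\alpha\cdot\Gamma_n}{-K\cdot\Gamma_n}.
\]
Choose an ample \(H\) such that \(\ell_n(H)\ne\ell_{n'}(H)\) whenever \(\ell_n\ne\ell_{n'}\). This excludes countably many hyperplanes. Again by the cone theorem, only finitely many rays have \(\ell_n(H)\) below a given bound. Let \(s\) be the minimum of the \(\ell_n(H)\).

Then \(A\) is nef. On each component, the face on which it vanishes is spanned by the rays with \(\ell_n(H)=s\). All these rays define the same form \(\ell\). The contraction theorem, applied to these faces, gives the maps \(\varphi_i\) and (ii).
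\end{proof}

We call a curve \emph{extremal} if it is contracted by some \(\varphi_i\), that is, if it has degree zero on \(A\). A boundary curve \(C\) is extremal if and only if \(C^\dagger\) is. In that case \(K\cdot C<0\), so \eqref{eq:adjunction} gives
\begin{equation}\label{eq:extremalboundary}
 C\simeq\PP^1,\qquad t(C)\leq1.
\end{equation}
Put
\[
 I^-=\{i:\ell(\xi_i)<0\}.
\]
If \(i\in I^-\) and \(\Gamma\subset S_j\) is extremal with \(j\ne i\), then \(D_{ji}\cdot\Gamma<0\). Therefore
\begin{equation}\label{eq:source}
 \text{for \(i\in I^-\), every extremal curve lies on \(S_i\) or is glued to a curve on \(S_i\).}
\end{equation}
In particular, \(I^-\) has at most two elements.

\subsection{One step}

The \emph{complexity} of \(X\) is the triple
\[
 \Bigl(\text{number of double curves},\ \sum_p(m_p-1),\ \sum_i\rho(S_i)\Bigr),
\]
ordered lexicographically. Here \(p\) runs over the points of the boundary curves, and \(\rho\) is the Picard number.

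\begin{proposition}\label{prop:step}
In the situation of Lemma~\ref{lem:ray}, one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The configuration \(X\) is of type \textup{(F)} or \textup{(R)}, and \(A^2=0\).
\item There is a semistable configuration \(X'\) of smaller complexity satisfying \textup{(a)--(c)} of Theorem~\ref{thm:mmp}. It carries a class \(A'\) such that \(K'\cdot A'=K\cdot A\) and \(A'+\eta K'\) is ample for small \(\eta>0\).
\end{enumerate}
\end{proposition}

\begin{proof}
We divide into cases according to \(I^-\). In each case we construct \(X'\), check (C2) and (C3), and compare \(c_1^2\), \(c_2\), and \(\chi\). Condition (C1) persists because triple points are only ever removed. The remaining assertions are checked at the end.

\smallskip
\noindent\emph{Case 1: \(I^-\) is empty.}
Since \(\sum\xi_i=0\), every \(\ell(\xi_i)\) vanishes. An extremal curve outside the boundary is therefore disjoint from the boundary. By \eqref{eq:xi} and (C3), an extremal boundary curve has \(C^2=(C^\dagger)^2=t(C)=0\).

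Suppose first that all \(\varphi_i\) are birational. Then no boundary curve is extremal, and we replace each \(S_i\) by \(W_i\). Nothing changes near the boundary. The number \(c_1^2\) does not decrease, \(c_2\) and \(\sum\rho(S_i)\) decrease, and \(\chi\) is unchanged.

If some \(W_i\) is a point, then \(D_i\) is numerically trivial, hence zero. Thus \(X=S_i\) is of type (F), and \(A=0\).

Otherwise some \(W_i\) is a curve. The divisor \(D_i\) has degree zero on the fibers, so its components are extremal. They have square zero and are therefore supports of whole fibers. Their partners are extremal of square zero too, so the neighboring components are also fibered. By connectedness, every \(\varphi_i\) is a \(\PP^1\)-fibration, and \(A^2=0\). Let \(W_i\) have genus \(g_i\), and let \(D_i\) consist of \(k_i\) fibers. Every fiber has Euler characteristic at least two, so
\[
 \chi(X)=\sum_i\Bigl(1-g_i-\frac{k_i}2\Bigr),\qquad
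 c_2(X)\geq\sum_i2(2-2g_i-k_i)=4\chi(X).
\]
The space \(X\) maps to the nodal curve \(\bigcup W_i\), whose dual graph is \(\mathcal D(X)\). The fibers are connected and have no first cohomology. Thus
\[
 b(X)=2\sum_ig_i+2b_1(\mathcal D(X))=2-2\chi(X),
\]
and \(X\) is of type (R).

\smallskip
In Cases 2--4 we assume that \(I^-=\{i\}\) and write \(\varphi\colon(S,D)\to W\) for \(\varphi_i\). Then \(D\) is positive on the extremal curves of \(S\). By \eqref{eq:xi}, an extremal boundary curve of \(S\) has nonnegative square. By \eqref{eq:source}, the extremal curves on the other components are exactly the partners of these boundary curves.

\smallskip
\noindent\emph{Case 2: \(I^-=\{i\}\) and \(\varphi\) is birational.}
No boundary curve is extremal, so the other \(\varphi_j\) are isomorphisms. Let \(\Phi\) be a nontrivial fiber, lying over \(p'\). It meets \(D\). The divisor \(E\) of Lemma~\ref{lem:birational} is negative on every curve of \(\Phi\), so it is effective with support \(\Phi\). Every divisor centered at \(p'\) therefore has discrepancy greater than \(-1\) for \((W,\varphi_*D)\). In particular, \(p'\) is not a node. It follows that \(\Phi\) meets \(D\) in a single point \(p\), which lies on a single boundary curve \(C\). With the notation of Lemma~\ref{lem:birational},
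\[
 \sigma_{p'}=\sigma_p+\varepsilon,\qquad
 \delta=\frac1{m_{p'}}-\frac1{m_p}=E\cdot C>0.
\]

Replace \(S\) by \(W\). For each such fiber, apply Lemma~\ref{lem:toric} with this \(\varepsilon\) at the point of \(C^\dagger\) corresponding to \(p\). The changes in \(C^2\) and \((C^\dagger)^2\) cancel, and the new slope on \(C^\dagger\) is \(-\sigma_p-\varepsilon=-\sigma_{p'}\). Thus (C2) and (C3) hold.

The toric blowup replaces a point of order \(m_p\) by one of order \(m_{p'}\). Lemma~\ref{lem:birational}(iii) applies to it with \(-\delta\) in place of \(\delta\). Hence the coefficient of \(\Gamma^+\) in the corresponding divisor \(E\) is negative, so that
\[
 K'\cdot\Gamma^+>0,
\]
and the blowup lowers \(c_1^2\) by exactly \(\delta^2/\varepsilon\). The contraction of \(\Phi\) raises \(c_1^2\) by at least this amount. In \(c_2\) we lose \(e(\Phi\setminus\{p\})\geq1\) and gain \(e(\Gamma^+\setminus\{p^+\})=1\). The number \(\chi\) is unchanged. The complexity decreases because \(m_{p'}<m_p\).

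\smallskip
\noindent\emph{Case 3: \(I^-=\{i\}\) and \(W\) is a curve.}
A general fiber \(F\) has \(D\cdot F>0\) and \((K_S+D)\cdot F<0\). Thus \(F\simeq\PP^1\) and \(D\cdot F=1\). Write
\[
 D=C+F_1+\dots+F_k,
\]
where \(C\) is a section and the \(F_j\) are vertical. Since \(F_j^2\geq0\), each \(F_j\) is the support of a fiber. It meets \(C\) at a node, so that fiber is reduced. Therefore \(F_j^2=0\), \(t(F_j)=1\), and \(K\cdot F_j=-1\). By \eqref{eq:adjunction} and (C3), \(F_j^\dagger\) is a \((-1)\)-curve in the smooth locus of its component. The curves \(F_j^\dagger\) are pairwise disjoint, and none lies on the component \(T\) containing \(C^\dagger\).

Delete \(S\), remove \(C^\dagger\) from the boundary of \(T\), and contract all \(F_j^\dagger\). Consider the third double curve through the triple point \(C\cap F_j\). It loses that triple point, and one of its two self-intersection numbers rises by one. Both slopes at that point are zero. Thus (C2) and (C3) hold.

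Put \(\kappa=K\cdot C\). Removing \(C^\dagger\) from the boundary changes \(c_1^2\) by \(-2\kappa+(C^\dagger)^2\), and each contraction adds one. By (C3), the sum of these changes is \(-2\kappa-C^2\). On the other hand, \((K_S+D+C)\cdot F=0\), so \((K_S+D+C)^2\leq0\) by the Hodge index theorem. This says that the deleted term satisfies
\[
 (K_S+D)^2\leq-2\kappa-C^2.
\]
Hence \(c_1^2\) does not decrease. In \(c_2\) we lose \(e(S\setminus D)\geq e(C)-k\) and gain \(e(C)-k\). The terms removed from \(\chi\) add up to \((1-g(C))-(1-g(C))-k+k=0\).

\smallskip
\noindent\emph{Case 4: \(I^-=\{i\}\) and \(W\) is a point.}
The divisor \(-(K_S+D)\) is ample. By Lemma~\ref{lem:ray}(iii), every class in \(N^1(X)\) restricts on \(S\) to a multiple of it. Each nonzero \(D_{ij}\) is therefore ample, hence connected, hence irreducible. Any two boundary curves of \(S\) meet, so \eqref{eq:extremalboundary} shows that there are one or two of them. Since \(-K_S\) is ample, \(S\) is rational and \(e(S)\geq3\).

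Delete \(S\) and contract the partners of its boundary curves. This does not change \(\chi\).

Suppose that \(D=C\) is irreducible. Put \(c=C^2\) and \(\kappa=K\cdot C\). Then \((K_S+D)^2=\kappa^2/c\). The curve \(C^\dagger\) has square \(-c\) and contracts to a point outside the boundary. By Lemma~\ref{lem:birational}(i), this raises \(c_1^2\) by \(\kappa^2/c\), so \(c_1^2\) is unchanged. In \(c_2\) we lose \(e(S)-2\geq1\) and gain one point.

Suppose that \(D=C_1+C_2\). The two curves are numerically proportional and \(C_1\cdot C_2=1\). Write \(C_1^2=c\), \(C_2^2=1/c\), and \(K_S+D\equiv-\lambda C_2\). Then
\[
 (C_1^\dagger)^2=-(1+c),\qquad (C_2^\dagger)^2=-(1+1/c).
\]
By Lemma~\ref{lem:birational}(ii), the two self-intersection numbers of the third double curve rise by \(1/(1+c)\) and \(c/(1+c)\). These numbers are also the two new slopes. Their sum is one, and one triple point disappears, so (C2) and (C3) hold. The two contractions raise \(c_1^2\) by
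\[
 \frac{\lambda^2}{1+c}+\frac{\lambda^2/c^2}{1+1/c}=\frac{\lambda^2}{c}=(K_S+D)^2.
\]
Thus \(c_1^2\) is unchanged. In \(c_2\) we lose \(e(S)-3\geq0\).

\smallskip
\noindent\emph{Case 5: \(I^-=\{i,j\}\).}
By \eqref{eq:source}, the extremal curves are components of \(D_{ij}\) and their partners. They are disjoint on each surface, and we perform the following operation for each of them. Let \(C\subseteq D_{ij}\) be extremal. By \eqref{eq:xi}, both \(C^2\) and \((C^\dagger)^2\) are negative. Hence \(t(C)=1\), and
\[
 C^2=-\frac{u}{u+v},\qquad (C^\dagger)^2=-\frac{v}{u+v}
\]
for coprime positive integers \(u,v\). Since \(K\cdot C<0\), formula \eqref{eq:adjunction} allows at most one singular point on \(C\). By \eqref{eq:slope}, there is one, and its order is \(u+v\). Thus \(K\cdot C=-1/(u+v)\).

Let \(G_1\subset S_i\) and \(G_2\subset S_j\) be the boundary curves meeting \(C\) and \(C^\dagger\). Their partners meet at a node \(x\) of a third component \((T,B)\). Contract \(C\) and \(C^\dagger\). Let \(\psi\colon T^+\to T\) be the weighted blowup at \(x\) giving the equations of \(G_1^\dagger\) and \(G_2^\dagger\) the weights \(v\) and \(u\). Its exceptional curve \(\Gamma^+\) has square \(-1/(uv)\). We take as new boundary the strict transform \(B^+\), in which the two branches are separated. This is again a pair.

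By Lemma~\ref{lem:birational}(ii), the self-intersection numbers change as follows:
\[
\begin{array}{c|cccc}
 \text{curve}&G_1&G_1^\dagger&G_2&G_2^\dagger\\ \hline
 \text{change}&1+v/u&-v/u&1+u/v&-u/v
\end{array}
\]
The same numbers give the new slopes. Each of the two double curves loses one triple point, so (C2) and (C3) hold.

We have \(K_{T^+}+B^+=\psi^*(K_T+B)-\Gamma^+\). Hence \(K'\cdot\Gamma^+>0\), and the blowup lowers \(c_1^2\) by \(1/(uv)\). The two contractions raise it by
\[
 \frac1{(u+v)^2}\Bigl(\frac{u+v}{u}+\frac{u+v}{v}\Bigr)=\frac1{uv}.
\]
The complement of the boundary gains only \(\Gamma^+\setminus B^+\simeq\C^*\), so \(c_2\) is unchanged. One rational double curve and one triple point disappear, so \(\chi\) is unchanged.

\smallskip
\noindent\emph{The polarization and the complexity.}
In every case, a component of \(X'\) is some \(W_j\) or a blowup of \(W_j\) on whose exceptional curves \(K'\) is positive. Let \(A'\) be the pullback of the ample classes in Lemma~\ref{lem:ray}(ii). Its degrees on the remaining boundary curves are those of \(A\). Thus \(A'\in N^1(X')\), and \(A'+\eta K'\) is ample for small \(\eta>0\).

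Outside Case 3, the projection formula gives \(K'\cdot A'=K\cdot A\). In Case 3, write \(A|_S\equiv aF\). The deleted term is \((K_S+D)\cdot aF=-a\), and the removal of \(C^\dagger\) from the boundary contributes \(-A\cdot C^\dagger=-a\). The equality therefore holds there too. In Cases 3--5 the number of double curves decreases, and so does the complexity.

\smallskip
\noindent\emph{The topology.}
Let \(\overline X\) be obtained from \(X'\) by collapsing each new curve \(\Gamma^+\) to a point. The maps \(\varphi_j\) induce a continuous surjection \(X\to\overline X\); in Case 3 we identify \(W\) with \(C^\dagger\) through \(C\). The nontrivial fibers of \(X\to\overline X\) and \(X'\to\overline X\) are fibers of the \(\varphi_j\) and the curves \(\Gamma^+\). They are connected and have no first rational cohomology. Thus \(X'\) is connected, which completes (C4), and \(b_1(X')=b_1(X)\) by the Leray spectral sequence.

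The dual complex is unchanged in Cases 1 and 2. In Cases 3 and 4 we remove the open star of a vertex whose link is a tree. In Case 5 we remove triangles along free edges. Its homotopy type is therefore preserved, and (a) follows. Property (b) is clear from the construction.

Finally, an admissible map on \(X'\) factors through \(\overline X\), and so defines a map on \(X\). A rational curve of \(X\) maps in \(\overline X\) to a point or onto the image of a rational curve of \(X'\). The new map is therefore admissible. The classes \([X]\) and \([X']\) have the same image in \(H_4(\overline X;\Z)\), which proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mmp}}\label{sec:proofmmp}

\begin{proof}
Apply Proposition~\ref{prop:step} as long as \(K\) is not nef and alternative (ii) occurs. The complexity decreases, so the process stops at a configuration of type (N), (F), or (R). Properties (a)--(c) are preserved under composition.

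Suppose that \(K^2>0\) and \(K\cdot H\geq0\). After adding a small multiple of \(K\) to \(H\), we have \(K\cdot H>0\). This is an open condition, so we may take \(H\) as in Lemma~\ref{lem:ray}. Then
\[
 K\cdot A=K\cdot H+sK^2>0,\qquad A^2=H\cdot A+sK\cdot A>0.
\]
Alternative (i) of Proposition~\ref{prop:step} is thus excluded. The next configuration has \(K'^2>0\), and \(K'\cdot(A'+\eta K')>0\). By induction, the process ends in type (N).
\end{proof}

\section{The inequality for configurations}\label{sec:inequality}

We combine the program with the logarithmic inequality. The following statement contains Theorem~\ref{main:B}.

\begin{theorem}\label{thm:configuration}
Let \(X\) be a regular semistable configuration. Then at least one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(c_2(X)\geq0\) and \(c_1^2(X)\leq3c_2(X)\);
\item \(\chi(X)<0\), \(c_1^2(X)\leq8\chi(X)\), \(b(X)=2-2\chi(X)\), and every component is birationally ruled.
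\end{enumerate}
Suppose that \(c_1^2(X)=3c_2(X)>0\) and that \(K\cdot H\geq0\) for some ample \(H\). Then there are a smooth compact ball quotient \(S\) and an admissible map \(f\colon X\to S\) with
\[
 f_*[X]=[S],\qquad e(S)=c_2(X),\qquad b_1(S)=b(X).
\]
The map \(f\) is a birational morphism on one component and has degree zero on the others.
\end{theorem}

\begin{proof}
\emph{The inequality.} Let \(X'\) be as in Theorem~\ref{thm:mmp}. In type (N), summing \eqref{eq:nefBMY} over the components gives \(c_2(X')\geq0\) and
\begin{equation}\label{eq:chain}
 c_1^2(X)\leq c_1^2(X')\leq3c_2(X')\leq3c_2(X).
\end{equation}
In type (F), we have \(\chi(X)=1\) and \(c_2(X)\geq3\). Lemma~\ref{lem:noether} then gives \(c_1^2(X)\leq9\), so (i) holds. In type (R), we have \(c_2(X)\geq4\chi(X)\), and hence \(c_1^2(X)\leq8\chi(X)\). This gives (i) if \(\chi(X)\geq0\) and (ii) otherwise.

\smallskip
\noindent\emph{The case of equality.} We may take \(X'\) of type (N). Equality holds throughout \eqref{eq:chain}, so every component \((T,B)\) of \(X'\) satisfies
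\begin{equation}\label{eq:componentequality}
 (K_T+B)^2=3e(T\setminus B).
\end{equation}
Let \((S,D)\) be a component for which this number is positive. We show that \(D=0\).

Otherwise Lemma~\ref{lem:equalitypair} gives a boundary curve \(C_0\subset S\) with
\[
 K'\cdot C_0=0,\qquad C_0^2<0,\qquad t(C_0)=0.
\]
Let \((T_1,B_1)\) be the component containing \(C_0^\dagger\). This curve has positive square and is a connected component of \(B_1\). The nef class \(K_{T_1}+B_1\) is orthogonal to it, and is therefore numerically trivial by the Hodge index theorem. By \eqref{eq:componentequality}, \(e(T_1\setminus B_1)=0\).

If \(B_1=C_0^\dagger\), then \(-K_{T_1}\) is nef and big. The surface \(T_1\) is then rational and \(e(T_1\setminus B_1)\geq1\), a contradiction. Hence \(B_1\) is disconnected. A pair with numerically trivial log canonical class and disconnected boundary has exactly two boundary curves; see Koll\'ar~\cite[Proposition~4.37]{KollarBook}. The second curve \(C_1\) is disjoint from \(C_0^\dagger\), so \(C_1^2<0\). It thus has the three properties of \(C_0\).

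Repeating the argument, we obtain an infinite sequence \(S=T_0,T_1,T_2,\dots\). For \(n\geq1\), the component \(T_n\) differs from \(S\), and its unique boundary curve of positive square is glued to \(T_{n-1}\). An equality \(T_m=T_n\) with \(1\leq m<n\) would give \(T_{m-1}=T_{n-1}\), and eventually \(S=T_{n-m}\). The components \(T_n\) are therefore all distinct, which is impossible.

Thus \(D=0\) and \(X'=S\). By Lemma~\ref{lem:equalitypair}, \(S\) is a smooth compact ball quotient. It contains no rational curve, so its identity map is admissible. Theorem~\ref{thm:mmp}(c) gives \(f\). On the surviving component, \(f\) is a continuous extension of a birational map, hence a morphism. Every other component is birationally ruled and \(f\) is constant along the ruling, so \(f\) has degree zero there.
\end{proof}

\section{Milnor fiber surgery}\label{sec:surgery}

We now prove Theorem~\ref{main:A}, in a form that specifies which case of equality occurs.

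\begin{theorem}\label{thm:surgery}
Let \(Y\subset\PP^N\) be a normal projective surface with hyperplane class \(L\), and let \(Z\) be obtained from \(Y\) by Milnor fiber surgery.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Either \(c_2(Z)\geq0\) and \(c_1^2(Z)\leq3c_2(Z)\), or \(Z\) is diffeomorphic to a blowup of a ruled surface over a curve of genus at least two.
\item If \(c_1^2(Z)=3c_2(Z)>0\) and \(K_Y\cdot L<0\), then \(Z\) is diffeomorphic to \(\PP^2\).
\item If \(c_1^2(Z)=3c_2(Z)>0\) and \(K_Y\cdot L\geq0\), then there is a degree-one map from \(Z\) to a smooth compact ball quotient \(S\) inducing an isomorphism on rational cohomology. If moreover \(Y\) has rational singularities, then \(Y\simeq S\).
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:proofsurgery}. It uses two theorems of Liu~\cite{Liu} on a closed symplectic four-manifold \((Z,\omega)\); see also Ohta--Ono~\cite{OO}. If \(K_Z\cdot[\omega]<0\), then \(Z\) is a blowup of \(\PP^2\) or of a ruled surface. If \(Z\) is minimal and \(K_Z^2<0\), then \(Z\) is a ruled surface over a curve of genus at least two.

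\subsection{The manifold and its configuration}\label{sec:construction}

Let \(\mathcal V_p\to(\C,0)\) be the smoothing chosen at \(p\). Lifting affine coordinates embeds \(\mathcal V_p\) in \(\C^N\times\C\). Choose two concentric Milnor balls at \(p\). Over the shell between them, the fiber over a small \(t\) is the graph of a normal vector field on \(Y\), which tends to zero in the \(C^1\)-topology with \(t\). Cutting off these vector fields gives subspaces \(Z_t\subset\PP^N\) with \(Z_0=Y\). They agree with \(Y\) outside the larger balls and with the Milnor fibers inside the smaller ones. For small \(t\ne0\), the space \(Z_t\) is a smooth manifold on which the Fubini--Study form restricts to a symplectic form \(\omega\). This is the manifold \(Z\).

We record the proof of \eqref{eq:chern}. Let \((\mu_+,\mu_0,\mu_-)\) be the inertia of the intersection form of \(M_p\), and let \(p_g\) be the geometric genus of the singularity. By Greuel--Steenbrink~\cite{GS} and Steenbrink~\cite{Steenbrink},
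\begin{equation}\label{eq:steenbrink}
 b_1(M_p)=0,\qquad \mu_++\mu_0=2p_g.
\end{equation}
The first equality gives the formula for \(c_2(Z)\), and shows that \(\mu_0\) is the first Betti number of the link. The sum of the Euler characteristic and the signature is then \(1+4p_g-\mu_0\) for \(M_p\), and \(1-\mu_0\) for a resolution of the germ. Both terms are additive. Comparing \(Z\) with a resolution of \(Y\) gives the second formula in \eqref{eq:chern}.

\begin{lemma}\label{lem:model}
There are a regular semistable configuration \(X\), an ample class \(H\in N^1(X)\), and a continuous map \(c\colon Z\to X\) such that \(c_*[Z]=[X]\) and
\[
 c_1^2(Z)=c_1^2(X),\quad c_2(Z)=c_2(X),\quad b_1(Z)\leq b(X),\quad
 K_Z\cdot[\omega]=K\cdot H=K_Y\cdot L.
\]
One component \(S_0\) of \(X\) is a resolution of \(Y\). The others lie over the singular points.
\end{lemma}

\begin{proof}
\emph{The configuration.} Resolve \(\mathcal V_p\) and its central fiber by blowups over \(p\), and apply semistable reduction~\cite{KKMS}. The base change does not alter \(Z\). The subsequent modifications are toroidal and projective, and they leave untouched the locus where the central fiber is smooth and reduced. After base change we thus have a resolution \(\mathcal X_p\to\mathcal V_p\), an isomorphism outside \(p\), whose central fiber is reduced with simple normal crossings. It carries a relatively ample divisor supported on the central fiber. Subtracting a multiple of that fiber, we may take this divisor to be exceptional.

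Let \(X\) be obtained from \(Y\) by inserting these central fibers. Conditions (C1) and (C2) are clear. Each double curve is a compact curve in some \(\mathcal X_p\), so (C3) is the usual triple point formula. If \(\sum a_iS_i\) is the sum of the relatively ample divisors, then
\[
 H=L+\eta\sum_ia_i\xi_i
\]
is ample for small \(\eta>0\). Since \(K\cdot\xi_i=0\), we have \(K\cdot H=K\cdot L=K_Y\cdot L\).

\smallskip
\noindent\emph{The characteristic numbers.} Inserting the \(\mathcal X_p\) into the family \(Z_t\) gives a six-manifold \(\mathcal Z\) over a disk, with central fiber \(X\) and a map to \(\PP^N\). The projection is holomorphic and semistable near the double curves and is a submersion elsewhere. Hence \(\mathcal Z\) retracts onto \(X\), and the retraction restricts to the collapsing map \(c\colon Z\to X\) of Clemens~\cite{Clemens}. This map is a homeomorphism over each \(S_i\setminus D_i\). Its fiber is a torus over a triple point and a circle over any other point of a double curve. Therefore \(c_*[Z]=[X]\) and \(e(Z)=c_2(X)\).

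The relative canonical bundles of the \(\mathcal X_p\) and the canonical bundles of the symplectic fibers patch to a complex line bundle on \(\mathcal Z\). It restricts to \(K_Z\) on \(Z\) and to \(K_{S_i}+D_i\) on \(S_i\). Since \(Z\) and \(X\) are homologous in \(\mathcal Z\), we obtain \(K_Z^2=K^2\) and \(K_Z\cdot[\omega]=K\cdot L\).

\smallskip
\noindent\emph{The first Betti number.} Let \(\alpha\in H^1(Z;\R)\). For a boundary curve \(C\subset S_i\), let \(\alpha(C)\) be the value of \(\alpha\) on a meridian of \(C\) in \(S_i\setminus D_i\subset Z\). The local equations \(xy=t\) and \(xyz=t\) show that \(\alpha(C^\dagger)=-\alpha(C)\) and that these numbers form a one-cocycle on \(\mathcal D(X)\). The cycle \(H_i\) gives a relation among the meridians in \(H_1(S_i\setminus D_i;\R)\), so
\[
 \sum_{C\subseteq D_i}(H\cdot C)\,\alpha(C)=0\qquad\text{for every }i.
\]
Suppose that the cocycle is the coboundary of a function on the vertices. The displayed relation says that this function is harmonic for the positive weights \(H\cdot C\). It is constant by the maximum principle, so all \(\alpha(C)\) vanish. Then \(\alpha\) vanishes on every fiber of \(c\), and it comes from \(H^1(X;\R)\) by the Leray spectral sequence. Hence \(b_1(Z)\leq b_1(X)+b_1(\mathcal D(X))\).
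\end{proof}

\subsection{Proof of Theorem~\ref{thm:surgery}}\label{sec:proofsurgery}

\begin{proof}
Let \(X\) be as in Lemma~\ref{lem:model}.

(i) Suppose that one of the two inequalities fails. Then alternative (ii) of Theorem~\ref{thm:configuration} holds, so \(\chi(X)<0\) and \(b_1(Z)\leq2-2\chi(X)\). Lemma~\ref{lem:noether} and the signature formula give
\[
 2\chi(X)=1-b_1(Z)+b_2^+(Z).
\]
Since \(Z\) is symplectic, \(b_2^+(Z)\geq1\). It follows that \(b_2^+(Z)=1\) and \(b_1(Z)\geq4\). A symplectic minimal model of \(Z\) has the same \(b_1\) and \(b_2^+\), so it satisfies \(K^2=9-4b_1-b_2^-<0\). By Liu's theorem, it is ruled over a curve of genus at least two.

(ii) Here \(K_Z\cdot[\omega]<0\), so \(Z\) is a blowup of \(\PP^2\) or of a ruled surface. Among these manifolds, only \(\PP^2\) has \(c_1^2=3c_2>0\).

(iii) Theorem~\ref{thm:configuration} gives \(f\colon X\to S\). The map \(f\circ c\) has degree one, so it is injective on rational cohomology. Since \(b_1(Z)\leq b(X)=b_1(S)\) and \(e(Z)=e(S)\), all Betti numbers of \(Z\) and \(S\) agree. The map is therefore an isomorphism on rational cohomology.

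Assume now that the singularities are rational. The exceptional curve \(E_p\subset S_0\) over \(p\) is a connected union of rational curves, so \(f(E_p)\) is a point. Suppose that the component on which \(f\) is birational lies over \(p\). Define \(g\colon X\to S\) to be \(f\) on the components over \(p\), and the constant \(f(E_p)\) elsewhere. This map is continuous, because the components over \(p\) meet the others only along \(E_p\). The map \(g\circ c\) has degree one and is constant outside \(M_p\). The pullback of a K\"ahler class is then an element of \(H^2(M_p,\partial M_p;\R)\) with positive square. This contradicts \eqref{eq:steenbrink}, since \(p_g=0\).

Thus \(f\) is birational on \(S_0\), and it descends to a birational morphism \(Y\to S\). Its fibers have no first cohomology because \(S\) is smooth. Hence \(e(Y)-e(S)\) is the number of contracted curves. But \(e(S)=e(Z)=e(Y)+\sum\mu_p\geq e(Y)\). No curve is contracted, and \(Y\simeq S\).
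\end{proof}

In terms of \(Y\) alone, the inequality is a lower bound for Milnor numbers.

\begin{corollary}\label{cor:milnor}
For a normal projective surface \(Y\) and any smoothings of its singular points,
\[
 e(Y)+\sum_p\mu_p\geq\min\{3\chi(\OO_Y),\,4\chi(\OO_Y)\}.
\]
In particular, every smoothing of a normal cone over a smooth curve of genus \(g\) satisfies \(\mu\geq3p_g-g\).
\end{corollary}

\begin{proof}
By \eqref{eq:chern}, the inequality \(c_1^2(Z)\leq3c_2(Z)\) reads \(c_2(Z)\geq3\chi(\OO_Y)\). A blowup of a ruled surface satisfies \(c_2\geq4\chi\). For the last assertion, let \(Y\) be the projective cone. Then \(e(Y)=3-2g\) and \(\chi(\OO_Y)=1-g+p_g\geq1\).
\end{proof}

\begin{remark}\label{rem:sums}
Let \(X\) be a regular semistable configuration without triple points, and let \(Z\) be a symplectic sum of its components along the boundary curves, in the sense of Gompf~\cite{Gompf}. Then \(Z\) is a smooth fiber of a family with central fiber \(X\) and local equation \(xy=t\); see Ionel--Parker~\cite[\S2]{IP}. The last two parts of the proof of Lemma~\ref{lem:model} apply to this family. Hence Theorem~\ref{thm:surgery}(i) also holds for \(Z\), whichever diffeomorphisms are used to identify the curves.
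\end{remark}

\section{Application to rational homology projective planes}\label{sec:planes}

We finish by proving Theorem~\ref{main:C}. Theorem~\ref{thm:surgery} determines the sign of the canonical class, and an argument of Manetti~\cite{Manetti} then removes the obstruction to a global smoothing.

We use two results of Park--Shin on a singularity admitting a QHD smoothing. It is rational and weighted homogeneous \cite[Corollary~10.2]{ParkShin}. Moreover, its local Riemann--Roch correction vanishes for every reflexive power of the canonical sheaf \cite[Corollary~8.4 and Theorem~10.1]{ParkShin}.

\begin{theorem}\label{thm:planes}
Let \(Y\) be a normal projective surface with the rational homology of \(\PP^2\), all of whose singular points admit QHD smoothings. Then \(Y\) is a smooth fake projective plane, or \(Y\) has a smoothing with general fiber \(\PP^2\). Consequently, these surfaces are exactly those listed in Theorem~\ref{main:C}.
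\end{theorem}

\begin{proof}
Let \(Z\) be obtained by surgery along QHD smoothings. Collapsing the Milnor fibers gives a rational homology equivalence \(Z\to Y\). Hence \(c_2(Z)=3\) and \(c_1^2(Z)=9\). If \(K_Y\cdot L\geq0\), then Theorem~\ref{thm:surgery}(iii) shows that \(Y\) is a smooth ball quotient, hence a fake projective plane.

Suppose that \(K_Y\cdot L<0\). By Theorem~\ref{thm:surgery}(ii), \(Z\) is diffeomorphic to \(\PP^2\). No positive multiple of \(K_Y\) is effective, so Serre duality gives
\[
 H^2(Y,\OO_Y)=H^2(Y,\OO_Y(-K_Y))=0.
\]
The singularities are rational and \(b_1(Y)=0\), so a resolution of \(Y\) has irregularity zero and \(\chi(\OO_Y)=1\). Since \(b_2(Y)=1\), we have \(K_Y^2>0\). The local corrections vanish, so Riemann--Roch gives
\[
 h^0(Y,\OO_Y(-K_Y))\geq\chi(\OO_Y(-K_Y))=1+K_Y^2>0.
\]
Multiplication by an anticanonical section now gives an injection
\[
 H^2(Y,T_Y)^*=\Hom(T_Y,\omega_Y)\hookrightarrow H^0(Y,\Omega_Y^{[1]}).
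\]
Reflexive forms on a rational singularity extend to a resolution; see Kebekus--Schnell~\cite{KS}. The last group is therefore zero.

Since \(H^2(Y,T_Y)=0\), the chosen local smoothings are induced by a smoothing of \(Y\); see Wahl~\cite[Proposition~6.4]{Wahl81}. It is projective because \(H^2(Y,\OO_Y)=0\). Its general fiber is diffeomorphic to \(Z\), and hence isomorphic to \(\PP^2\) by Yau~\cite{Yau}.

As QHD singularities are weighted homogeneous, Canedo--Urz\'ua~\cite[Theorem~1.1]{CUplane} applies. It states that the normal degenerations of \(\PP^2\) with rational singularities are the surfaces in (ii) and (iii) of Theorem~\ref{main:C}. Conversely, these degenerations have the rational homology of \(\PP^2\) and induce a QHD smoothing at each singular point; see \cite[\S2]{CUplane}.
\end{proof}

\end{document}
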